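\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algpseudocode,algorithm}
\usepackage[colorlinks=true]{hyperref}
\usepackage[margin=0.9in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dom}{dom}
\newcommand{\vp}{\varphi}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Generalized Newton Methods with Wolfe Linesearch:\\
Polylogarithmic Iteration Bounds for Random Linear Programs,\\
Lasso Problems, and Support Vector Machines}
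\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper proves that a generalized Newton method with the Wolfe linesearch solves three classical families of random nonsmooth convex problems in a polylogarithmic number of iterations. The families are linear programs, Lasso problems, and support vector machines with an $n\times d$ Gaussian data matrix, where $n$ and $d$ are proportional. With high probability, accuracy $\varepsilon$ is reached from the origin in $O(\log^9(n/\varepsilon))$ iterations, uniformly as the quadratic regularization tends to zero. A random linear program is solved exactly with $O(\log^9n)$ linear systems, whereas the earlier worst-case, average-case, and smoothed bounds for Newton-type methods grow as a power of the dimension. The proof rests on a nonasymptotic comparison theorem, which dominates the joint law of the solutions of two Gaussian convex programs by product measures and loses only a polynomial factor.
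\end{abstract}

\section{Introduction}\label{intro}

Newton-type methods usually solve large linear programs, Lasso problems, and support vector machines in a few dozen iterations, and this number barely grows with the size of the problem. Such behavior is a main motivation for {\em semismooth Newton methods} \cite{lst} and {\em coderivative-based Newton methods} \cite{kmpt,m24}. Chao, Mordukhovich, Shi, and Zhang \cite{cmsz} globalized the latter by the {\em Wolfe linesearch}, proved local superlinear convergence under metric regularity and semismoothness$^*$, and reported strong performance on Lasso problems and on quadratic programs of support vector type with Gaussian data. Subsequent work treats nonmonotone linesearches \cite{klm}, other globalizations \cite{nvv}, degenerate solutions \cite{dfl,lw}, and global rates in terms of Lipschitz and growth constants \cite{ads}. These results do not explain why the {\em total} number of iterations is small. The local theorems do not say when the fast phase begins, and the constants in the global ones deteriorate as the problem approaches a polyhedral one.

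The same question has a long history for interior-point methods. For a linear program with $d$ variables and $n$ constraints, the worst-case number of Newton steps is of order $\sqrt n$ \cite{renegar} or $\sqrt d$ \cite{ls}, up to logarithmic factors. The average-case analyses \cite{ajpy,hb,ye} and the smoothed analyses \cite{dst,st} remove the dependence on the conditioning of the data, but they keep a power of the dimension. Mizuno, Todd, and Ye \cite{mty} gave a heuristic argument for logarithmic growth, which treats the subspace defining each Newton system as freshly random. The obstacle to a proof is that this subspace is rescaled by the current iterate, which depends on all the data.

In this paper, we prove a {\em polylogarithmic} bound for the convex composite problem
\begin{equation}\label{P}
\mbox{minimize }\;\vp(x):=\sum_{j=1}^n g\big(\ip{a_j}{x}\big)+\frac{\lambda}{2}\|x\|^2-\ip{b}{x}\;\mbox{ over }\;x\in\R^d,
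\end{equation}
where the vectors $a_j$ are independent and Gaussian, $n$ is proportional to $d$, and $\lambda\ge0$ may vanish. Three choices of $g$ give linear programs in the Gaussian case of Borgwardt's model \cite{borgwardt}, dual Lasso problems, and support vector machines. Our algorithm follows the central path of \eqref{P} and applies the coderivative-based Newton iteration with the Wolfe linesearch to a sequence of $C^{1,1}$ models. The main result, Theorem~\ref{thm:main}, says that with high probability it finds an $\varepsilon$-optimal solution in
\[
O\big(\log^9(n/\varepsilon)\big)
\]
iterations, all inner iterations included. To the best of our knowledge, this is the first bound smaller than every power of the dimension for a Newton-type method on random linear programs of proportional size.

The proof has three ingredients. The first is deterministic: if the logarithm of each slack varies slowly along the central path, then long steps along the path lead to well-conditioned models. The second is a {\em comparison theorem}, by which the solutions of two convex programs sharing a Gaussian matrix behave like coordinatewise functions of independent Gaussian pairs, up to a polynomial factor in probabilities. This theorem does not identify the scalar parameters of those functions. The third ingredient recovers enough information about the parameters from exact identities satisfied by the central path, and shows that the slacks do vary slowly.

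Several ideas are borrowed. Quadratic continuation of a barrier appears in \cite{bz}, and long steps based on coordinatewise stability appear in \cite{cmtv,kls}. The asymptotic description of high-dimensional estimators by proximal mappings of Gaussian variables is due to El Karoui et al.\ \cite{ek} and to Donoho and Montanari \cite{dm}. Our density computation is of Kac--Rice type, as in \cite{ams,mbb}, where it is carried out on the exponential scale. Here we need polynomial precision, because a single exceptional coordinate can shorten a Newton step.

Section~\ref{sec_pre} describes the random models and their central paths. Section~\ref{sec_alg} presents the algorithm and its deterministic analysis. The comparison theorem is proved in Section~\ref{sec_comp}, and the main result in Section~\ref{sec_slow}. Section~\ref{sec_app} contains applications, and Section~\ref{sec_conc} discusses the scope of the results.

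We write $\|\cdot\|$ for the Euclidean and spectral norms, $\|x\|_H:=\ip{x}{Hx}^{1/2}$, $t_\pm:=\max\{\pm t,0\}$, and $g^*$ for the Fenchel conjugate of $g$. A number $K\ge2$ is fixed throughout. Unless stated otherwise, $C$ and $c$ are positive constants that depend only on $K$ and may change from line to line, $u\lesssim v$ means $u\le Cv$, and $n$ exceeds a threshold depending only on $K$.

\section{Preliminaries on Random Models and Central Paths}\label{sec_pre}

For a function $\Phi$ of class $C^{1,1}$, the {\em generalized Hessian} $\partial^2\Phi(x)$ is the limiting coderivative of $\nabla\Phi$ at $x$. We use only the inclusions
\begin{equation}\label{incl}
\big\{Hw\;\big|\;H\in\partial_B\nabla\Phi(x)\big\}\subset\partial^2\Phi(x)(w)\subset\big\{Hw\;\big|\;H\in{\rm co}\,\partial_B\nabla\Phi(x)\big\},
\end{equation}
where $\partial_B\nabla\Phi(x)\ne\emptyset$ consists of the limits of classical Hessians at points tending to $x$; see \cite[Sections~2 and 4]{cmsz}. Let $A\in\R^{n\times d}$ be the matrix with rows $a_j^T$.

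\begin{assumption}\label{ass}
The vectors $a_j$ are independent with law $\mathcal N(\bar a,I_d)$, we have $0\le\lambda\le Kn$, and $b=\bar b+A^Tz^\natural$ with deterministic $\bar b$ and $z^\natural$. One of the following holds:

{\bf(LP)} $g$ is the indicator function of $(-\infty,1]$, and $\nu:=1/2$.

{\bf(LA)} $g$ is the indicator function of $[-1,1]$, and $\nu:=1$.

{\bf(SV)} $g(t)=(1-t)_+$, and $\nu:=\E(Z-\|\bar a\|)_+^2$ with $Z\sim\mathcal N(0,1)$.\\
In cases {\rm(LP)} and {\rm(LA)}, $\bar a=0$, $n/K\le\|\bar b\|\le Kn$, and $\|z^\natural\|_\infty\le K$. In case {\rm(SV)}, $\bar b=0$ and $z^\natural=0$. In all cases, $(1+1/K)d\le\nu n$ and $n\le Kd$.
\end{assumption}

This assumption is in force everywhere except in Section~\ref{sec_comp}. It implies that $\|\bar a\|\lesssim1$. All our constructions commute with rotations of $\R^d$, so we take $\bar a$ and $\bar b$ to be nonnegative multiples of the first basis vector $\mathbf e_1$. We write $x=(x_1,x_\perp)$ and $A=[U,G]$, where $U\in\R^n$ is the first column. Then $G$ is a standard Gaussian matrix independent of $U$. Given an accuracy $\varepsilon\in[\exp(-n^{1/20}),1]$, set
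\[
N:=4n/\varepsilon,\qquad L:=\log N,\qquad\mbox{so that }\;L^6=o(\sqrt n).
\]

For $\mu>0$, the logarithmic smoothing $g_\mu(t)$ is defined in the three cases, respectively, as
\[
-\mu\log(1-t),\qquad-\mu\log(1-t^2),\qquad\max_{0<u<1}\big\{u(1-t)+\mu\log u+\mu\log(1-u)\big\}.
\]
The {\em slack} is $s(t,\mu):=(\mu/g_\mu''(t))^{1/2}$. In case (LP) it equals $1-t$.

\begin{lemma}[\bf properties of the smoothing]\label{lem:smooth}
For $0<\mu\le2$ and $t\in\dom g_\mu$, we have:

{\bf(i)} $|\partial_ts|\le1$, $\;|\mu\partial_\mu s|\le s$, and $\;|\mu\partial_\mu g_\mu'|\le\mu/s$.

{\bf(ii)} $\dist(t,\{-1,1\})/\sqrt2\le s\le9+|t|$, $\;s\ge\mu/(3+2|g_\mu'|)$, and $[t-s/2,t+s/2]\subset\dom g_\mu$.

{\bf(iii)} $g(t)+g^*(g_\mu'(t))-tg_\mu'(t)\le\mu$.
\end{lemma}
\begin{proof}
In case (LP), $g_\mu'=\mu/s$. In case (LA), $g_\mu'=\mu/(1-t)-\mu/(1+t)$ and $s^{-2}=(1-t)^{-2}+(1+t)^{-2}$. In both cases the left-hand side of (iii) is $|g_\mu'|-tg_\mu'$, and all the assertions follow directly.

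In case (SV), $g_\mu'=-u$ for the maximizing $u$. The numbers $v^+:=\mu/u$ and $v^-:=\mu/(1-u)$ satisfy $v^+-v^-=t-1$, which gives
\[
v^\pm=\mu\pm\tfrac12(t-1)+\tfrac12\sqrt{4\mu^2+(t-1)^2},\qquad s^2=(v^+)^2+(v^-)^2,\qquad\mu\partial_\mu g_\mu'=(1-t)\mu/s^2.
\]
Hence $|\partial_tv^+|+|\partial_tv^-|=1$, $\;0\le\mu\partial_\mu v^\pm\le2\mu$, and $\max\{|t-1|,2\sqrt2\mu\}\le s\le4\mu+|t-1|$. This proves (i) and (ii). The left-hand side of (iii) is either $u(t-1)\le uv^+=\mu$ or $(1-u)(1-t)\le(1-u)v^-=\mu$.
\end{proof}

\begin{lemma}[\bf typical data matrices]\label{lem:typ}
There is an event $\cA$ of probability at least $1-e^{-c\log^2n}$ on which:

{\bf(A1)} $\|A\|\lesssim\sqrt n$ and $\|U\|_\infty\lesssim\log n$.

{\bf(A2)} For all $x$, we have $\|(Ax)_+\|_1\gtrsim n\|x\|$ in cases {\rm(LP)} and {\rm(SV)}, and $\|Ax\|_1\gtrsim n\|x\|$ in case {\rm(LA)}. In particular, $\|Ax\|\gtrsim\sqrt n\|x\|$.

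{\bf(A3)} The empirical distribution function of the $U_j$ is uniformly within $n^{-1/4}$ of that of $\mathcal N(\|\bar a\|,1)$.
\end{lemma}
\begin{proof}
Standard Gaussian estimates give (A1), and the Dvoretzky--Kiefer--Wolfowitz inequality gives (A3). For (A2), we use Gordon's inequality in the form of \cite{toh}: if $A_0,Z,Z'$ are independent and standard Gaussian, $\psi$ is continuous, and $x,u$ range over compact sets, then for every $\alpha\in\R$,
\[
\PP\Big(\min_x\max_u\big\{\ip{u}{A_0x}+\psi(u)\big\}<\alpha\Big)\le2\,\PP\Big(\min_x\max_u\big\{\|x\|\ip{Z}{u}+\|u\|\ip{Z'}{x}+\psi(u)\big\}\le\alpha\Big).
\]
In cases (LP) and (SV), take $A_0=A-\E A$, $\|x\|=1$, $u\in[0,R]^n$, and $\psi(u)=-\|\bar a\|\sum_ju_j$. The min-max on the left is at most $R\min_x\|(Ax)_+\|_1$. On the right, the choice $u_j=\min\{R,(Z_j-\|\bar a\|)_+\}$ gives at least $\|u\|(\|u\|-\|Z'\|)$. If $R$ is a large constant, then $\E\|u\|^2\ge(1+\frac1{2K})d$, and so this value is $\gtrsim n$ with probability $1-e^{-cn}$. In case (LA), use $u\in[-R,R]^n$, $\psi=0$, and the projection of $Z$ onto this cube.
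\end{proof}

The {\em central path} $x(\mu)$ consists of the minimizers of \eqref{P} with $g$ replaced by $g_\mu$. Along it we write
\[
t:=Ax,\qquad y_j:=g_\mu'(t_j)-z_j^\natural,\qquad s_j:=s(t_j,\mu),\qquad f_j:=(\mu\partial_\mu g_\mu')(t_j),
\]
and a dot denotes the derivative with respect to $\log\mu$. The optimality condition and its derivative read
\begin{equation}\label{kkt}
A^Ty=\bar b-\lambda x,\qquad A^T\dot y=-\lambda\dot x,\qquad\dot y_j=\mu s_j^{-2}\,\dot t_j+f_j,\qquad|f_j|\le\mu/s_j.
\end{equation}

\begin{lemma}[\bf a priori estimates]\label{lem:apriori}
On $\cA$, the point $x(\mu)$ exists and is unique for $\mu\in[1/N,2]$, and:

{\bf(i)} $\|x\|\lesssim1$, $\;\|y\|_1\lesssim n$, $\;\|s\|\lesssim\sqrt n$, and $s_j\gtrsim\mu/n\ge N^{-2}$.

{\bf(ii)} In cases {\rm(LP)} and {\rm(LA)}, $\|A^Ty\|\gtrsim n$. In case {\rm(SV)}, at least $cn$ indices satisfy $|y_j|\ge1/2$ and $s_j\ge1$. In all cases, $\|y\|\gtrsim\sqrt n$.

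{\bf(iii)} $\vp(x)-\min\vp\le n\mu$, and the first two derivatives of $x,y,s$ in $\log\mu$ are bounded by $N^C$.
\end{lemma}
\begin{proof}
In cases (LP) and (LA), property (A2) shows that all feasible points satisfy $\|x\|\lesssim1$. In case (SV), $g_\mu(t)\ge t_-/2-C\log(2+|t|)$, so the smoothed objective is coercive by (A2). It is strictly convex in all cases, which gives existence and uniqueness.

In cases (LP) and (LA), Lemma~\ref{lem:smooth}(iii) yields $\sum_j|g_\mu'(t_j)|\le n\mu+\ip{b-\lambda x}{x}\lesssim n$. Moreover, the $j$th entry of $AA^Ty=\|\bar b\|U-\lambda t$ is at least $n/K$ whenever $U_j\ge K^2+1$. By (A3) there are at least $cn$ such indices, and so $\|A^Ty\|\gtrsim n$ by (A1).

In case (SV), put $u_j:=-y_j\in(0,1)$. Then $u_jt_j\le1+\mu$ for all $j$, while $t_j\le0$ implies $u_j\ge1/2$ and $s_j\ge1$. Thus $0\le\lambda\|x\|^2=\sum_ju_jt_j\le3n-\|t_-\|_1/2$, and (A2) applied to $-x$ gives $\|x\|\lesssim1$. The number of indices with $t_j\le0$ equals $n$ if $x=0$, and otherwise it is at least $(\|t_-\|_1/\|t\|)^2\gtrsim n$.

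The bounds on $s$ now follow from Lemma~\ref{lem:smooth}(ii). By Lemma~\ref{lem:smooth}(iii), the duality gap between $x$ and $(g_\mu'(t_j))_j$ is at most $n\mu$. Finally, the Hessian of the smoothed objective is bounded below by $N^{-C}I$, and the derivatives of $g_\mu$ up to order four are bounded by $N^C$ along the path. Implicit differentiation completes the proof.
\end{proof}

\section{Path-Following Newton Method with Wolfe Linesearch}\label{sec_alg}

Given $\mu$, closed intervals $I_j\subset\dom g_\mu$, and numbers $\bar D_j>0$, let $\hat g_j$ be the $C^1$ function that equals $g_\mu$ on $I_j$ and has second derivative $\bar D_j$ outside $I_j$. Define
\begin{equation}\label{model}
\Phi(x):=\sum_{j=1}^n\hat g_j\big(\ip{a_j}{x}\big)+\frac\lambda2\|x\|^2-\ip{b}{x},\qquad\bar H:=\lambda I+A^T\diag(\bar D_j)A.
\end{equation}
The model $\Phi$ is finite, convex, and of class $C^{1,1}$, but in general not of class $C^2$. In the stages $k\ge1$ of the following algorithm, the inner loop is the method GRNM-W of \cite{cmsz} without the regularization term. The algorithm uses only $A$, $b$, $\lambda$, $g$, and $\varepsilon$.

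\begin{algorithm}[H]
\caption{Path-following generalized Newton method with the Wolfe linesearch}\label{alg}
{\bf Input:} $\varepsilon$ and $0<\sigma_1<\sigma_2<1$. Put $x:=0$ and $\mu_k:=\exp(-k/L^7)$.
\begin{algorithmic}[1]
\For{$k=0,1,\ldots$}
\State If $k=0$, set $I_j:=\{t\;|\;L^{-5/2}\le s(t,1)\le L^{3/2}\}$ and $\bar D_j:=1$.
\State If $k\ge1$, set $\bar t:=Ax^{k-1}$, $\;\bar s_j:=s(\bar t_j,\mu_{k-1})$, $\;I_j:=[\bar t_j-\bar s_j/2,\bar t_j+\bar s_j/2]$, and $\bar D_j:=\mu_{k-1}/\bar s_j^2$. Abort if some $\bar s_j$ is undefined.
\State Form $\Phi$ and $\bar H$ by \eqref{model} with $\mu=\mu_k$.
\While{$\|\nabla\Phi(x)\|_{\bar H^{-1}}>N^{-5}$}
\State Find $w$ with $-\nabla\Phi(x)=\bar Hw$ if $k=0$, and with $-\nabla\Phi(x)\in\partial^2\Phi(x)(w)$ if $k\ge1$.
\State Replace $x$ by $x+\alpha w$, where $\alpha>0$ is any stepsize such that
\[
\Phi(x+\alpha w)\le\Phi(x)+\sigma_1\alpha\ip{\nabla\Phi(x)}{w},\qquad\ip{\nabla\Phi(x+\alpha w)}{w}\ge\sigma_2\ip{\nabla\Phi(x)}{w}.
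\]
\EndWhile
\State Set $x^k:=x$. If $\mu_k\le2/N$, return $x^k$.
\EndFor
\end{algorithmic}
\end{algorithm}

An {\em iteration} means one pass through lines 6 and 7. By \eqref{incl}, it requires one linear system.

\begin{lemma}[\bf progress of Wolfe steps]\label{lem:wolfe}
Suppose that $\bar H\succ0$ and $\ell_1\bar H\preceq\nabla^2\Phi\preceq\ell_2\bar H$ wherever the Hessian exists, with $\ell_1>0$. Then each iteration is well-defined and multiplies $\Phi(x)-\min\Phi$ by at most $1-2\sigma_1(1-\sigma_2)(\ell_1/\ell_2)^i$, where $i=1$ if $k=0$ and $i=2$ if $k\ge1$.
\end{lemma}
\begin{proof}
A direction exists by \eqref{incl}. For $k\ge1$, every admissible direction satisfies $Hw=-\nabla\Phi(x)$ for some symmetric $H$ with $\ell_1\bar H\preceq H\preceq\ell_2\bar H$. Thus in both cases $w$ is a descent direction with
\[
\ip{\nabla\Phi(x)}{w}^2/\|w\|_{\bar H}^2\ge(\ell_1/\ell_2)^{i-1}\|\nabla\Phi(x)\|_{\bar H^{-1}}^2\ge2\ell_1(\ell_1/\ell_2)^{i-1}\big(\Phi(x)-\min\Phi\big).
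\]
A Wolfe stepsize exists since $\Phi$ is bounded below. The second Wolfe condition forces $\alpha\ell_2\|w\|_{\bar H}^2\ge(1-\sigma_2)|\ip{\nabla\Phi(x)}{w}|$, and inserting this into the first one proves the estimate.
\end{proof}

\begin{definition}[\bf slow central paths]\label{def:slow}
{\rm The central path is {\em slow} if for all $j$,
\[
L^{-2}\lesssim s_j(1)\lesssim L\qquad\mbox{and}\qquad|\dot t_j(\mu)|\lesssim L^6s_j(\mu)\;\mbox{ whenever }\;\mu\in[1/N,1].
\]}
\end{definition}

For comparison, \eqref{kkt} gives $\ip{\dot t}{\dot y}\le0$ and hence $\sum_j(\dot t_j/s_j)^2\le n$ for arbitrary data. This is the origin of the classical factor $\sqrt n$.

\begin{theorem}[\bf complexity along slow paths]\label{thm:det}
If $\cA$ occurs and the central path is slow, then Algorithm~{\rm\ref{alg}} returns a point $x$ with $\vp(x)\le\min\vp+\varepsilon$ after $O(L^9)$ iterations. The implied constant depends only on $\sigma_1$ and $\sigma_2$.
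\end{theorem}
\begin{proof}
We show by induction that $x(\mu_k)$ minimizes the model of stage $k$ and that
\begin{equation}\label{track}
\|A(x^k-x(\mu_k))\|\le N^{-3}.
\end{equation}
For $k=0$, each $t_j(1)$ lies in the interior of $I_j$. Hence $\nabla\Phi(x(1))=0$, and Lemma~\ref{lem:wolfe} applies with $\ell_1=L^{-3}$ and $\ell_2=L^5$.

Let $k\ge1$. Since $s_j\gtrsim N^{-2}$, estimate \eqref{track} for $k-1$ and Lemma~\ref{lem:smooth} show that $\bar s_j$ is defined and equals $(1+o(1))s_j(\mu_{k-1})$. Slowness and Lemma~\ref{lem:smooth}(i) give $|\dot s_j|\lesssim L^6s_j$. As $\log\mu$ changes by only $L^{-7}$, we get $|t_j(\mu_k)-\bar t_j|=o(\bar s_j)$. Thus $t_j(\mu_k)$ is interior to $I_j$, and $\nabla\Phi(x(\mu_k))=0$. By Lemma~\ref{lem:smooth}(i), $\bar D_j/5\le g_{\mu_k}''\le5\bar D_j$ on $I_j$, so we may take $\ell_1=1/5$ and $\ell_2=5$.

In either case, the stopping test gives $\|x^k-x(\mu_k)\|_{\bar H}\le N^{-5}/\ell_1$. This implies \eqref{track} because $\bar D_j\gtrsim N^{-2}$.

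Each stage starts with $\Phi-\min\Phi\le\frac{\ell_2}{2}\|x-x(\mu_k)\|_{\bar H}^2\lesssim L^5n$ and has ended once this difference is below $N^{-10}/(2\ell_2)$. By Lemma~\ref{lem:wolfe}, stage $0$ takes $O(L^9)$ iterations and every other stage takes $O(L)$. There are at most $L^8+1$ stages. The final $\mu_k$ lies in $[1/N,2/N]$, the output is feasible, and $\vp$ is $Cn$-Lipschitz on its domain near $x(\mu_k)$. Lemma~\ref{lem:apriori}(iii) therefore bounds the error by $n\mu_k+CnN^{-3}\le\varepsilon$.
\end{proof}

\section{Comparison of Gaussian Convex Programs with Product Laws}\label{sec_comp}

This section is independent of Assumption~\ref{ass}. Let $(1+1/K)m\le n\le2Km$, $M\ge n$, and $0\le\lambda\le M$. Consider $C^1$ functions $\psi_{ji}\colon\R\to\R$, for $j\le n$ and $i=1,2$, such that
\[
|\psi_{ji}(0)|\le M,\qquad1/M\le\psi_{ji}'\le M.
\]
For $T\in\R^{n\times2}$ put $Y(T):=(\psi_{ji}(T_{ji}))$ and $D_{ji}:=\psi_{ji}'(T_{ji})$. The columns of $T$ are denoted by $T_1,T_2$, and similarly for other matrices. Let $G\in\R^{n\times m}$ be standard Gaussian, and let $\cG$ be the event that its singular values lie in $[1,M]$. On $\cG$, the equation
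\begin{equation}\label{two}
G^TY(GX)+\lambda X=0
\end{equation}
is the optimality condition for two strongly convex programs, and so it has a unique solution $X^*\in\R^{m\times2}$.

\begin{definition}[\bf product laws]
{\rm A {\em parameter} is a pair $\Pi=(\Sigma,\chi)$ of $2\times2$ matrices, where $\Sigma\succ0$ and $\chi$ is upper triangular with diagonal entries $\chi_1,\chi_2>0$. The mapping $T\mapsto W:=T+Y(T)\chi$ is a diffeomorphism that acts row by row. The {\em product law} $\PP_\Pi$ is the law of $T$ under which the rows of $W$ are independent $\mathcal N(0,\Sigma)$ vectors.}
\end{definition}

If $\gamma_\Sigma$ denotes the density of a matrix with independent $\mathcal N(0,\Sigma)$ rows, then $\PP_\Pi$ has the density
\[
p_\Pi(T)=\gamma_\Sigma(W)\prod_{j,i}(1+\chi_iD_{ji}).
\]

\begin{theorem}[\bf comparison with product laws]\label{thm:comp}
For every $r\ge1$ there are $C,c>0$, depending only on $K$ and $r$, with the following property. Suppose that each parameter $\Pi$ is assigned a Borel set $E_\Pi$ with $\PP_\Pi(E_\Pi)\le\varpi$. Then on $\cG$, outside an event of probability at most $M^C(\varpi+e^{-cn})$, there exist a parameter $\Pi=(\Sigma,\chi)$ and a matrix $T\notin E_\Pi$ such that:

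{\bf(i)} $\|T-GX^*\|\le M^{-r}$ and $\|\Sigma-X^{*T}X^*\|\le M^{-r}$.

{\bf(ii)} $\big|\chi_1\|Y(T)_1\|-\sqrt m\,\|X_1^*\|\big|\le M^{-r}$.

{\bf(iii)} $\displaystyle\Big|\lambda\chi_i+\sum_j\frac{\chi_iD_{ji}}{1+\chi_iD_{ji}}-m\Big|\le\frac{m}{8K}\;$ for $i=1,2$.
\end{theorem}
\begin{proof}
In this proof, constants may depend on $r$. Let $\varsigma:=M^{-r-20}$, and let $Z\in\R^{n\times2}$ and $Z'\in\R^{m\times2}$ be standard Gaussian, independent of each other and of $G$. On $\cG$, define $(X,T)$ by
\begin{equation}\label{pert}
T-GX=\varsigma Z,\qquad G^TY(T)+\lambda X=\varsigma Z'.
\end{equation}
By strong convexity, the left-hand sides form a diffeomorphism in the variables $(X,T)$. The absolute value of its Jacobian is $\det H_1\det H_2$, where $H_i:=\lambda I+G^T\diag_j(D_{ji})G$. We proceed in four claims.\\[1ex]
{\bf Claim~1:} {\em On $\cG$, outside an event of probability $e^{-cn}$, we have $\|X-X^*\|+\|T-GX^*\|\le M^7\varsigma$, and $(X,T)$ belongs to the region}
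\[
\mathcal R:=\big\{\|X\|\le M^5,\;\|T\|\le M^7,\;X^TX\succeq M^{-C}I\big\}.
\]
The mapping in \eqref{two} is strongly monotone with modulus $1/M$. This gives $\|X^*\|\le M^4$, and it gives the first assertion when $\|Z\|,\|Z'\|\le M$. Given $G$ and $Z$, the density of $X$ is at most $(2M^3/\varsigma)^{2m}$. If $X$ has a singular value below $\eta$, then one of its columns is within $2\eta$ of the line spanned by the other. Such matrices with $\|X\|\le M^5$ have volume at most $2(2M^5)^{m+1}(4\eta)^{m-1}$. Taking $\eta=M^{-C}$ with $C$ large proves the claim.

Now fix $(X,T)\in\mathcal R$, and put
\[
Y:=Y(T),\qquad S:=X^TX,\qquad\Sigma:=S+\varsigma^2I,\qquad\Gamma:=Y^TY+\varsigma^2I.
\]
Cholesky factorization gives a unique upper triangular $\chi$ with positive diagonal such that
\begin{equation}\label{chi}
\chi^T\Gamma\chi=mS.
\end{equation}
The matrices $S,\Sigma,\Gamma,\chi$ and their inverses have norms at most $M^C$. Let $\Pi:=(\Sigma,\chi)$ and $W:=T+Y\chi$. By the change of variables \eqref{pert}, the law of the random pair restricted to $\cG$ has the density
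\begin{equation}\label{dens}
p(X,T)=\varrho\cdot\E'\big[\det H_1\det H_2\,\mathbf 1_\cG\big].
\end{equation}
Here $\varrho$ is the density at $(T,\lambda X)$ of the Gaussian vector $V:=(GX+\varsigma Z,\;\varsigma Z'-G^TY)$, in which $X$ and $Y$ are held fixed, and $\E'$ is the expectation conditioned on $V=(T,\lambda X)$.\\[1ex]
{\bf Claim~2:} $\varrho\le M^C\gamma_\Sigma(W)\,(2\pi)^{-m}(\det\Gamma)^{-m/2}\,e^{m-\lambda\tr\chi}$.

The first block of $V$ has $n$ independent rows with covariance $\Sigma$. Choose an orthonormal basis of $\R^m$ whose first two vectors span the range of $X$. Then the last $m-2$ rows of the second block are independent of each other and of the rest of $V$, with covariance $\Gamma$. The remaining four entries have conditional covariance at least $\varsigma^2I$. Hence
\[
\det{\rm Cov}(V)\ge(\det\Sigma)^n(\det\Gamma)^{m-2}\varsigma^8.
\]
The quadratic form in the exponent of a centered Gaussian density is the Fenchel conjugate of half the variance. Therefore, for all $\Lambda\in\R^{n\times2}$ and $\Lambda'\in\R^{m\times2}$, its value at $(T,\lambda X)$ is at least
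\[
\ip{\Lambda}{T}+\lambda\ip{\Lambda'}{X}-\tfrac12\tr(\Lambda\Sigma\Lambda^T)-\tfrac12\tr(\Lambda'\Gamma\Lambda'^T)+\ip{\Lambda}{Y\Lambda'^TX}.
\]
Take $\Lambda:=W\Sigma^{-1}$ and $\Lambda':=XS^{-1}\chi^T$. Then $\Lambda'^TX=\chi$, and $\tr(\Lambda'\Gamma\Lambda'^T)=2m$ by \eqref{chi}. The last display becomes $\frac12\tr(W\Sigma^{-1}W^T)+\lambda\tr\chi-m$, which proves the claim.\\[1ex]
{\bf Claim~3:} {\em Let $\pi_i$ be the probability that a Poisson variable of mean $\lambda\chi_i$ and Bernoulli variables of means $\chi_iD_{ji}/(1+\chi_iD_{ji})$, $j\le n$, all independent, sum to $m-4$. Then}
\[
\E'\big[\det H_1\det H_2\,\mathbf 1_\cG\big]\le M^C\,\pi_1\pi_2\,(m!)^2(\det\chi)^{-m}e^{\lambda\tr\chi}\prod_{j,i}(1+\chi_iD_{ji}).
\]

Project $G$ on the left away from the range of $Y$ and on the right away from the range of $X$. The resulting block is independent of $V$. Completing this block with fresh Gaussian entries, we obtain under $\E'$ a standard Gaussian matrix $G^0$ with ${\rm rank}(G-G^0)\le4$. Let $H_i^0$ be $H_i$ with $G^0$ in place of $G$, and put $l:=m-4$. By the interlacing of singular values, $\det H_i$ is at most $\|H_i\|^4$ times the product of the $l$ largest eigenvalues of $H_i^0$. On $\cG$, this is at most $M^C$ times the sum of the $\binom m4$ principal minors of $H_i^0$ of order $l$.

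By the Cauchy--Binet formula, each such minor has the form
\[
\Delta=\sum_{|I|=|J|}\lambda^{l-|J|}\Big(\prod_{j\in I}D_{ji}\Big)\big(\det G^0_{IJ}\big)^2,
\]
where $J$ runs over the subsets of a set of $l$ columns. If $|J|=h$, then $(\det G^0_{IJ})^2$ is distributed as a product of independent chi-square variables with $1,\ldots,h$ degrees of freedom. Its mean is $h!$, and its $L^2$ norm is $h!\sqrt{(h+1)(h+2)/2}\le m\,h!$. Minkowski's inequality thus gives $\|\Delta\|_{L^2}\le m\,\E'\Delta$, while
\[
\E'\Delta=l!\,\chi_i^{-l}\sum_{h=0}^l\frac{(\lambda\chi_i)^{l-h}}{(l-h)!}\sum_{|I|=h}\prod_{j\in I}\chi_iD_{ji}=l!\,\chi_i^{-l}\,e^{\lambda\chi_i}\,\pi_i\prod_j(1+\chi_iD_{ji}).
\]
The claim now follows from the Cauchy--Schwarz inequality.\\[1ex]
{\bf Claim~4:} {\em The assertions of the theorem hold.}

By \eqref{chi}, $(\det\chi)^2\det\Gamma=m^2\det S$. Inserting Claims~2 and 3 into \eqref{dens} and using Stirling's formula, we get on $\mathcal R$ the estimate
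\begin{equation}\label{dom}
p(X,T)\le M^C\pi_1\pi_2\,p_\Pi(T)\Big(\frac{m}{2\pi e}\Big)^m(\det S)^{-m/2}=M^C\pi_1\pi_2\,p_\Pi(T)\,\gamma_{S/m}(X).
\end{equation}
For fixed $(X,T)\in\mathcal R$, the logarithms of the last two densities are $M^C$-Lipschitz in $(S,\chi)$ on a neighborhood of radius $M^{-C}$. Round $(S,\chi)$ to a grid of mesh $M^{-C'}$ with $C'$ large. This changes these densities by a factor of at most two, and it produces at most $M^C$ different pairs $(\hat S,\hat\chi)$, with parameters $\hat\Pi:=(\hat S+\varsigma^2I,\hat\chi)$. For each of these pairs, $p_{\hat\Pi}(T)\gamma_{\hat S/m}(X)$ is a probability density. Integrating \eqref{dom} and summing over the grid, we see that the event $T\in E_{\hat\Pi}$ contributes at most $M^C\varpi$.

If the left-hand side of (iii) exceeds $m/(16K)$ for the unrounded $\chi_i$, then $\pi_i\le e^{-cn}$ by Chernoff's bound. The same integration shows that this event contributes at most $M^Ce^{-cn}$.

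Outside these events and that of Claim~1, the parameter $\hat\Pi$ and the matrix $T$ satisfy (i) and (iii). Since $n\ge(1+1/K)m$ and $D_{j1}\ge1/M$, property (iii) forces $\chi_1\lesssim M$. The first diagonal entry of \eqref{chi} reads $\chi_1^2(\|Y_1\|^2+\varsigma^2)=m\|X_1\|^2$, and this gives (ii).
\end{proof}

\section{Polylogarithmic Iteration Bound}\label{sec_slow}

We return to the central path at a fixed $\mu\in[1/N,1]$. For a number $\chi>0$, define
\[
\tau:=\sqrt{\chi\mu},\qquad P_j:=\frac{\tau^2}{\tau^2+s_j^2},\qquad Q_j:=1-P_j,\qquad e_j:=\chi Q_jf_j,\qquad\kappa:=\sum_jP_jQ_j,
\]
and let $P,Q$ be the corresponding diagonal matrices. Then
\begin{equation}\label{ebound}
|e_j|\le\tau\sqrt{P_jQ_j}=P_js_j,\qquad Q_j/s_j=\sqrt{P_jQ_j}/\tau.
\end{equation}
We call $\chi$ {\em balanced} if $|\lambda\chi+\sum_jP_j-d|\le d/(4K)$.

The number $\kappa$ roughly counts the constraints that are neither clearly active nor clearly inactive. It is small near the end of the path, and to retain concentration there we use truncated weights. Let $\vartheta$ be the $\lceil L^2\rceil$th largest of the numbers $P_jQ_j$, and put
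\[
\omega_j:=\min\{P_jQ_j,\vartheta\},\qquad\kappa^\flat:=\sum_j\omega_j,\qquad e_j^\flat:=e_j\sqrt{\omega_j/(P_jQ_j)}.
\]
Then $\kappa-L^2\le\kappa^\flat\le\kappa$ and $\|e^\flat\|\le\tau\sqrt{\kappa^\flat}$, and $e-e^\flat$ has at most $L^2$ nonzero entries. Finally, decompose the velocity as
\[
\dot x=p+\xi,\qquad p\in\mathcal V:={\rm span}\{\mathbf e_1,x\},\qquad\xi\perp\mathcal V.
\]

\begin{proposition}[\bf Gaussian description of the path]\label{prop:cav}
On $\cA$, outside an event of probability $e^{-cL^2}$, there are balanced numbers $\chi_0$ and $\chi$ such that:

{\bf(i)} $\|t+\chi_0y\|_\infty\lesssim L$ and $\big|\chi_0\|y\|-\sqrt d\,\|x_\perp\|\big|\le1$.

{\bf(ii)} If $\|x_\perp\|\ge1/n$, then there is $\beta\in\R$ such that $\zeta:=A\xi+\chi\dot y-\beta y$ and $\sigma:=\max\{\|\xi\|,\tau\}$ satisfy
\begin{gather}
\|\zeta\|_\infty\lesssim L\sigma,\qquad|\ip{PU}{\zeta}|+|\ip{Pt}{\zeta}|\lesssim L\sigma\sqrt n,\qquad|\ip{Qy}{\zeta}|\lesssim L\sigma\|y\|,\label{g1}\\
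|\ip{(Q-P)e^\flat}{\zeta}|\lesssim L\sigma\tau\sqrt{\kappa^\flat},\qquad\sum_j\omega_j\zeta_j^2\ge\tfrac14\sigma^2\kappa^\flat\;\mbox{ if }\;\sigma>\tau.\label{g2}
\end{gather}
Here $\tau,P,Q,e^\flat,\omega,\kappa^\flat$ are associated with $\chi$.
\end{proposition}
\begin{proof}
Let $\delta:=N^{-r_0}$, where the constant $r_0$ is chosen at the end. Call a quantity {\em negligible} if it is bounded by $N^{C_1}\delta$, where $C_1$ denotes constants that do not depend on $r_0$. Condition on a vector $U$ satisfying the bound in (A1), and put $\mu^1:=\mu$ and $\mu^2:=\mu\exp(\delta)$.

Given bounded numbers $\hat x^1,\hat x^2$, let $\psi_{ji}(u):=g_{\mu^i}'(U_j\hat x^i+u)-z_j^\natural$, where $g_{\mu^i}'$ is continued by its tangent lines outside the interval $\{N^{-3}\le s\le N\}$. By Lemma~\ref{lem:apriori}, this modification has no effect near the path. Theorem~\ref{thm:comp} applies with $m=d-1$ and $M=N^8$, and we choose $r$ with $M^{-r}\le\delta^4$.

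We now define the sets $E_\Pi$. Under $\PP_\Pi$, the vector
\[
\tilde\zeta:=(W_2-\alpha W_1)/\delta,\qquad\alpha:=\Sigma_{12}/\Sigma_{11},
\]
has the law $\mathcal N(0,\tilde\sigma^2I)$ with $\delta^2\tilde\sigma^2=\Sigma_{22}-\Sigma_{12}^2/\Sigma_{11}$. It is independent of $W_1$, and hence of $\tilde t:=U\hat x^1+T_1$. Mark with tildes the quantities $y,P,Q,e^\flat,\omega,\kappa^\flat$ computed from $\tilde t$ and $\chi_2$. Let $E_\Pi$ be the set where one of the following inequalities fails:
\begin{gather*}
\|W_1\|_\infty\le L\sqrt{\Sigma_{11}},\qquad\|\tilde\zeta\|_\infty\le L\tilde\sigma,\qquad\sum_j\tilde\omega_j\tilde\zeta_j^2\ge\tfrac12\tilde\sigma^2\tilde\kappa^\flat,\\
|\ip{v}{\tilde\zeta}|\le L\tilde\sigma\|v\|\quad\mbox{for }\;v\in\big\{\tilde PU,\;\tilde P\tilde t,\;\tilde Q\tilde y,\;(\tilde Q-\tilde P)\tilde e^\flat\big\}.
\end{gather*}
The inequalities involving $\tilde t$ are imposed only when all $\tilde t_j$ lie in the interval above. For the third inequality, we use the bound
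\[
\PP\Big(\sum_j\omega_jZ_j^2\le\tfrac12\sum_j\omega_j\Big)\le\exp\Big(-\frac{(\sum_j\omega_j)^2}{16\sum_j\omega_j^2}\Big),
\]
valid for nonnegative weights and independent standard Gaussian $Z_j$; see \cite[Lemma~1]{lm}. By the truncation, its right-hand side is at most $e^{-L^2/16}$. The other inequalities are Gaussian tail bounds, and so $\PP_\Pi(E_\Pi)\le e^{-cL^2}$.

Take a union bound over $(\hat x^1,\hat x^2)$ in a grid of mesh $M^{-r-10}$. The total failure probability is $N^C(e^{-cL^2}+e^{-cn})\le e^{-c'L^2}$. Now select the grid point nearest to $(x_1(\mu^1),x_1(\mu^2))$. By \eqref{kkt} and strong monotonicity, $\|X_i^*-x_\perp(\mu^i)\|\le\delta^4$. Take $\Pi$ and $T\notin E_\Pi$ from Theorem~\ref{thm:comp}, and set $\chi_0:=\chi_1$ and $\chi:=\chi_2$. Since $D_{ji}s_j^2/\mu-1$ is negligible, both numbers are balanced by Theorem~\ref{thm:comp}(iii). In particular, they lie in $[N^{-C_1},N^{C_1}]$. The vector $t+\chi_0y-Ux_1-W_1$ is negligible and $\Sigma_{11}\lesssim1$. Together with Theorem~\ref{thm:comp}(ii), this proves (i).

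Suppose that $\|x_\perp\|\ge1/n$. By Taylor's formula, Lemma~\ref{lem:apriori}(iii), and Theorem~\ref{thm:comp}(i), the quantities
\[
\frac{T_2-\alpha T_1}{\delta}-A\xi,\qquad\frac{Y_2-Y_1}{\delta}-\dot y,\qquad\tilde\sigma-\|\xi\|,\qquad\tilde t-t
\]
are negligible. With $\beta:=(\alpha\chi_1-\chi_{12}-\chi_2)/\delta$, we have the identity
\[
\tilde\zeta=\frac{T_2-\alpha T_1}{\delta}+\chi_2\frac{Y_2-Y_1}{\delta}-\beta Y_1.
\]
As $\|Y_1\|\gtrsim\sqrt n$, it implies that $|\beta|\le N^{C_1}$, and then that $\tilde\zeta-\zeta$ is negligible. All the other quantities with tildes are $N^{C_1}$-Lipschitz functions of $\tilde t$, and the right-hand sides in \eqref{g1} and \eqref{g2} are at least $N^{-C_1}$. Thus for large $r_0$, the inequalities expressing $T\notin E_\Pi$ imply (ii).
\end{proof}

\begin{theorem}[\bf random central paths are slow]\label{thm:slow}
With probability at least $1-e^{-c\log^2n}$, the event $\cA$ occurs and the central path is slow.
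\end{theorem}
\begin{proof}
Fix $\mu\in[1/N,1]$, and suppose that $\cA$ and the conclusions of Proposition~\ref{prop:cav} hold. The next four claims are deterministic.\\[1ex]
{\bf Claim~1:} {\em Every balanced $\chi$ satisfies $\tau\lesssim1$ and $\lambda\chi\lesssim n$. Moreover, one of the following holds: {\rm(a)} $\lambda\chi\gtrsim n$; {\rm(b)} $\tau\gtrsim1$; {\rm(c)} $\sum_jP_j(\alpha_1U_j+\alpha_2t_j)^2\gtrsim n(\alpha_1^2+\alpha_2^2)$ for all $\alpha_1,\alpha_2\in\R$.}

Balance gives $\lambda\chi\lesssim n$. Since $n\ge(1+1/K)d$, it also gives $n\lesssim\sum_jQ_j\le\|s\|^2/\tau^2$, whence $\tau\lesssim1$.

Suppose that $\lambda\chi<d/4$. Then $\sum_jP_j\ge d/2$, so the set $J:=\{j\;|\;P_j\ge1/(4K)\}$ has at least $d/4$ elements. For $j\in J$ we have $\dist(t_j,\{-1,1\})\le\sqrt2s_j\le3\sqrt K\tau$. Let $\eta>0$ be a small constant. If $3\sqrt K\tau>\eta^2$, then (b) holds. Otherwise, let $\alpha_1^2+\alpha_2^2=1$, and consider $j\in J$ with $|\alpha_1U_j+\alpha_2t_j|<\eta^2$. Then $|\alpha_1U_j\pm\alpha_2|<2\eta^2$ for one of the signs. If $|\alpha_1|\ge\eta$, this confines $U_j$ to two intervals of length at most $4\eta$. If $|\alpha_1|<\eta$, it forces $|U_j|\ge1/(4\eta)$. For small $\eta$, property (A3) allows at most $d/8$ such indices, and (c) follows.\\[1ex]
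{\bf Claim~2:} {\em We have $\|x_\perp\|\gtrsim1$, $\;\|t\|_\infty\lesssim L$, $\;\|y\|_\infty\lesssim L^2$, and $\|y\|\lesssim L\sqrt n$.}

Apply Claim~1 to $\chi_0$. In cases (a) and (b) we get $\chi_0\gtrsim1$, and then $\|x_\perp\|\gtrsim1$ by Proposition~\ref{prop:cav}(i) and $\|y\|\gtrsim\sqrt n$. In case (c), $\|Gx_\perp\|^2=\|t-x_1U\|^2\gtrsim n$ leads to the same conclusion. Consequently $\sqrt n\lesssim\chi_0\|y\|\lesssim\sqrt n$, and so $\chi_0\lesssim1$.

It follows that $|t_j+\chi_0g_\mu'(t_j)|\lesssim L$ for all $j$. Since $g_\mu'$ is increasing, this gives $\max_jt_j-\min_jt_j\lesssim L$. Combined with $\|t\|\lesssim\sqrt n$, it yields $\|t\|_\infty\lesssim L$ and then $\chi_0\|y\|_\infty\lesssim L$. Finally,
\[
n\lesssim\chi_0^2\|y\|^2\le\chi_0^2\|y\|_\infty\|y\|_1\lesssim\chi_0Ln.
\]
Thus $\chi_0\gtrsim1/L$, which proves both bounds on $y$.

Proposition~\ref{prop:cav}(ii) is now available. Put $v:=Ap+\beta y$ and $\rho:=\zeta+v$, so that $\rho=\dot t+\chi\dot y$. The third relation in \eqref{kkt} then gives
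\begin{equation}\label{local}
\dot t=Q\rho-e,\qquad\chi\dot y=P\rho+e.
\end{equation}
It remains to control $v$ and the scale $\sigma$ of $\zeta$.\\[1ex]
{\bf Claim~3:} {\em With $\Theta:=\tau\sqrt\kappa+L\sigma$, we have $\|v\|\lesssim L^4\Theta$ and $\|v\|_\infty\lesssim L^5\Theta/\sqrt n$.}

By Claim~2, each $p'=\alpha_1\mathbf e_1+\alpha_2x\in\mathcal V$ has norm comparable to $|\alpha_1|+|\alpha_2|$. Define
\[
B(p',p):=\ip{Ap'}{PAp}+\lambda\chi\ip{p'}{p},\qquad q:=\ip{y}{Qy}.
\]
Claim~1 for $\chi$ shows that
\begin{equation}\label{stiff}
|B(p',p)|\lesssim n\|p'\|\|p\|,\qquad B(p,p)\gtrsim nL^{-2}\|p\|^2.
\end{equation}
Here in case (b) we use (A2) and $P_j\gtrsim L^{-2}$, which holds since $s_j\lesssim L$.

By \eqref{kkt}, we have $\ip{Ap'}{\dot y}=-\lambda\ip{p'}{p}$ for $p'\in\mathcal V$. Also $A^Ty\in\mathcal V$, so that $\ip{y}{\dot t-Ap}=\ip{A^Ty}{\xi}=0$. Substituting \eqref{local} into these identities, we obtain
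\begin{align}
B(p',p)+\beta\ip{Ap'}{Py}&=-\ip{Ap'}{P\zeta+e},\label{e1}\\
\beta q-\ip{Ap}{Py}&=\ip{y}{e-Q\zeta}.\label{e2}
\end{align}
By \eqref{g1} and $\|e\|\le\tau\sqrt\kappa$, the right-hand sides are at most $C\sqrt n\|p'\|\Theta$ and $CL\sqrt n\,\Theta$ in absolute value. Adding \eqref{e1} with $p'=p$ to $\beta$ times \eqref{e2} gives
\begin{equation}\label{e3}
B(p,p)+\beta^2q\lesssim L\sqrt n\,(\|p\|+|\beta|)\,\Theta.
\end{equation}

Next we verify that
\begin{equation}\label{e4}
n\beta^2\lesssim\beta^2q+n\|p\|^2+\Theta^2.
\end{equation}
This is clear if $q\gtrsim n$, which always holds in case (SV) by Lemma~\ref{lem:apriori}(ii) and $\tau\lesssim1$. In the other two cases, take $p':=A^Ty$. The same lemma gives
\[
\ip{Ap'}{Py}=\|p'\|^2-\ip{Ap'}{Qy}\ge\big(cn-C\sqrt{nq}\big)\|p'\|.
\]
If $q/n$ is below a small constant, then \eqref{e1} and \eqref{stiff} yield $|\beta|\lesssim\|p\|+\Theta/\sqrt n$. This proves \eqref{e4}.

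Combining \eqref{stiff}, \eqref{e3}, and \eqref{e4}, we get $n(\|p\|+|\beta|)^2\lesssim L^3\sqrt n(\|p\|+|\beta|)\Theta+\Theta^2$. Hence $\|p\|+|\beta|\lesssim L^3\Theta/\sqrt n$. The vector $v$ is a combination of $U,t,y$ with coefficients of this size, and so the claim follows from (A1) and Claim~2.\\[1ex]
{\bf Claim~4:} {\em We have $|\dot t_j|\lesssim L^6s_j$ for all $j$.}

Let $R:=(\sum_jP_jQ_j\rho_j^2)^{1/2}$. By \eqref{ebound} and \eqref{local},
\begin{equation}\label{speed}
|\dot t_j|/s_j\le1+\sqrt{P_jQ_j}\,|\rho_j|/\tau\le1+\min\{R,\|\rho\|_\infty\}/\tau.
\end{equation}
By \eqref{local}, the inequality $\ip{\dot t}{\dot y}=-\lambda\|\dot x\|^2\le0$ reads $R^2\le\|e\|^2-\ip{(Q-P)e}{\rho}$. In the last term, the part $e-e^\flat$ contributes at most $L\tau R$ by the Cauchy--Schwarz inequality. The part $e^\flat$ contributes at most $C\tau\sqrt{\kappa^\flat}(L\sigma+L^4\Theta)$ by \eqref{g2} and Claim~3. Therefore,
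\begin{equation}\label{upper}
R^2\lesssim L^4\tau^2\kappa+L\tau R+L^5\tau\sigma\sqrt{\kappa^\flat}.
\end{equation}
On the other hand, $\kappa\le n$ and $L^6=o(\sqrt n)$, so Claim~3 gives $\|v\|_\infty\le CL^5\tau+o(\sigma)$. If $\sigma>\tau$, then \eqref{g2} and the triangle inequality give $\frac12\sigma\sqrt{\kappa^\flat}\le R+\sqrt{\kappa^\flat}\|v\|_\infty$. Hence
\begin{equation}\label{lower}
\sigma\sqrt{\kappa^\flat}\lesssim R+L^5\tau\sqrt\kappa,
\end{equation}
and this also holds trivially if $\sigma=\tau$. Inserting \eqref{lower} into \eqref{upper} yields $R^2\lesssim L^5\tau R+L^{10}\tau^2\kappa$, that is,
\[
R\lesssim L^5\tau(1+\sqrt\kappa).
\]
If $\kappa\le2L^2$, then $R\lesssim L^6\tau$. If $\kappa>2L^2$, then $\kappa^\flat\ge\kappa/2$, so $\sigma\lesssim L^5\tau$ by \eqref{lower}, and $\|\rho\|_\infty\le\|\zeta\|_\infty+\|v\|_\infty\lesssim L^6\tau$. In both cases the claim follows from \eqref{speed}.\vspace*{0.05in}

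To finish the proof, apply Claim~4 on a grid of values of $\log\mu$ that has mesh $N^{-C}$ and contains $0$. The total failure probability is at most $N^Ce^{-cL^2}+\PP(\cA^c)$. By Lemma~\ref{lem:apriori}, the ratios $\dot t_j/s_j$ are Lipschitz in $\log\mu$ with a constant polynomial in $N$, so a sufficiently fine grid gives the bound on all of $[1/N,1]$. The bounds on $s_j(1)$ follow from Claim~2 and Lemma~\ref{lem:smooth}(ii).
\end{proof}

We can now state the main result of the paper.

\begin{theorem}[\bf polylogarithmic complexity]\label{thm:main}
For every $K\ge2$ there exist $n_0$ and $c>0$ with the following property. Let Assumption~{\rm\ref{ass}} hold with $n\ge n_0$, and let $\exp(-n^{1/20})\le\varepsilon\le1$. Then with probability at least $1-e^{-c\log^2n}$, every run of Algorithm~{\rm\ref{alg}} returns a point $x$ with $\vp(x)\le\min\vp+\varepsilon$ after
\[
O\big(\log^9(n/\varepsilon)\big)
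\]
iterations. The implied constant depends only on the Wolfe parameters.
\end{theorem}
\begin{proof}
Combine Theorems~\ref{thm:det} and \ref{thm:slow}.
\end{proof}

The lower restriction on $\varepsilon$ is harmless: for smaller $\varepsilon$, the classical factor $\sqrt n$ is itself bounded by a power of $\log(1/\varepsilon)$.

\section{Applications to Linear Programming, Lasso, and Support Vector Machines}\label{sec_app}

\subsection{Exact Solution of Random Linear Programs}

Consider the linear program
\begin{equation}\label{lp}
\mbox{maximize }\;\ip{b}{x}\;\mbox{ subject to }\;\ip{a_j}{x}\le1,\quad j=1,\ldots,n,
\end{equation}
with a fixed $b\ne0$ and independent standard Gaussian vectors $a_j$. By Wendel's theorem \cite{wendel}, $n=2d$ is the threshold for its feasible set to be bounded with high probability. The next result covers every fixed ratio above this threshold.

\begin{corollary}[\bf exact solution]\label{cor:lp}
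Let $(2+2/K)d\le n\le Kd$. With probability at least $1-C/n$, the optimal vertex of \eqref{lp} is found by $O(\log^9n)$ iterations of Algorithm~{\rm\ref{alg}} and one more linear system.
\end{corollary}
\begin{proof}
Scale $b$ to have norm $n$. By rotational invariance, we may take $b=nZ/\|Z\|$ with a standard Gaussian vector $Z$ independent of $A$. Almost surely on $\cA$, there is a unique solution $x^*$, with a set $\mathcal B$ of exactly $d$ active constraints. Let $s_j^*$ and $y_j^*$ be its slacks and multipliers.

If $j\notin\mathcal B$, then $x^*$ is the solution of the problem without constraint $j$, and the latter solution is independent of $a_j$. Every centered Gaussian density is at most one on $[1/2,1]$. Hence $s_j^*\ge n^{-2}$ for all $j\notin\mathcal B$, outside an event of probability $1/n$.

Next fix $A\in\cA$, a vertex with active set $\mathcal B'$ and normal cone $\mathcal C$, and $j\in\mathcal B'$. Let $\mathcal S$ be the set of vectors $\sum_{i\in\mathcal B'}\eta_ia_i\in\mathcal C$ of norm at most $2\sqrt n$ with $\eta_j<n^{-3}$. The translates $\mathcal S+hn^{-3}a_j$, $h=0,\ldots,n^2-1$, are disjoint subsets of $\mathcal C$. Since $\|a_j\|\lesssim\sqrt n$, they have comparable Gaussian measures, and so $\PP(Z\in\mathcal S)\lesssim n^{-2}\PP(Z\in\mathcal C)$. Summing over $j$ and over the vertices shows that $y_j^*\ge n^{-3}$ for all $j\in\mathcal B$, outside an event of probability $C/n$.

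On the central path, $\ip{y-y^*}{s-s^*}=0$ gives $\sum_j(y_j^*s_j+\mu s_j^*/s_j)=n\mu$. Thus $s_j\le n^4\mu$ for $j\in\mathcal B$, and $s_j\ge n^{-3}$ for $j\notin\mathcal B$. Run the algorithm with $\varepsilon=n^{-8}$. By \eqref{track}, the $d$ smallest slacks of its output are those indexed by $\mathcal B$, and $x^*$ solves the corresponding $d$ equations.
\end{proof}

\subsection{Lasso Problems}

Let $A^T$ be the design matrix of $d$ observations $b=A^Tz^\natural+\bar b$, with signal $z^\natural\in\R^n$ and noise $\bar b$. For $\lambda>0$, case (LA) of \eqref{P} is the dual of
\begin{equation}\label{lasso}
\mbox{minimize }\;F(z):=\tfrac12\|A^Tz-b\|^2+\lambda\|z\|_1\;\mbox{ over }\;z\in\R^n.
\end{equation}

\begin{corollary}[\bf complexity for Lasso]
In case {\rm(LA)} of Theorem~{\rm\ref{thm:main}}, let $x^k$ be the output and put $z_j:=g_{\mu_k}'(\ip{a_j}{x^k})$. Then $F(z)\le\min F+(1+\lambda)\varepsilon$ with the same probability.
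\end{corollary}
\begin{proof}
On the central path, the vector $z(\mu):=(g_\mu'(t_j))_j$ satisfies $b-A^Tz(\mu)=\lambda x$. By weak duality and Lemma~\ref{lem:smooth}(iii),
\[
F(z(\mu))-\min F\le F(z(\mu))+\lambda\vp(x)=\lambda\big(\|z(\mu)\|_1-\ip{z(\mu)}{t}\big)\le\lambda n\mu.
\]
The stopping test and $\bar D_j\lesssim N^3$ give $\|z-z(\mu_k)\|\le N^{-3}$, and $F$ is $Cn^{3/2}$-Lipschitz near $z(\mu_k)$.
\end{proof}

Neither sparsity of the signal nor a lower bound on $\lambda$ is required.

\subsection{Support Vector Machines}

Consider labels $l_j\in\{-1,1\}$ and independent feature vectors $v_j\sim\mathcal N(l_j\bar a,I_d)$. The linear support vector machine without intercept and with penalty $\Lambda>0$ is
\[
\mbox{minimize }\;\tfrac12\|x\|^2+\Lambda\sum_{j=1}^n\big(1-l_j\ip{v_j}{x}\big)_+\;\mbox{ over }\;x\in\R^d.
\]
After division by $\Lambda$, this is case (SV) with $a_j=l_jv_j$ and $\lambda=1/\Lambda$. Under the size condition of Assumption~\ref{ass}, properties (A1) and (A2) show that $\ip{a_j}{x}\le0$ for at least $cn$ indices, whatever $x$ is. Thus the data are not separable and $\min\vp\gtrsim n$. Theorem~\ref{thm:main} gives relative error $O(\varepsilon/n)$ in $O(\log^9(n/\varepsilon))$ iterations, with the same bound for every penalty $\Lambda\ge1/(Kn)$.

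\section{Conclusions}\label{sec_conc}

We have shown that a generalized Newton method with the Wolfe linesearch needs only polylogarithmically many iterations on Gaussian linear programs, Lasso problems, and support vector machines of proportional size. The reason is geometric: with high probability, the logarithm of every slack has polylogarithmic speed along the central path.

The result has limits. It concerns Algorithm~\ref{alg}, and it does not bound the iterations of the methods CNFB and CNAL of \cite{cmsz} or of standard primal-dual interior-point codes. It is asymptotic, and neither the exponent $9$ nor the threshold $n_0$ has been optimized. The proof of Theorem~\ref{thm:comp} uses the Gaussian law in an essential way. Extensions to other distributions, to unbounded ratios $n/d$, and to small random perturbations of an arbitrary matrix remain open.

\end{document}
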